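\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\abs}{\lvert\cdot\rvert}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bk}{\mathbf{k}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The unitary dual of $\Sp_{2n}$ and $\SO_{2n+1}$]{On the unitary dual of $p$-adic $\Sp_{2n}$ and $\SO_{2n+1}$}
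\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all irreducible unitary representations of $p$-adic $\Sp_{2n}$ and split $\SO_{2n+1}$. Up to unitary induction from a general linear group, they are parametrized by a good parity representation of Arthur type and a finite set of integer arrays, subject to two parity conditions. This extends Lo's classification in purely bad parity to the whole unitary dual. It follows that the Aubert involution preserves unitarity. We also prove that there are isolated unitary representations not of Arthur type, which disproves conjectures of Tadi\'c and of Hazeltine, Jiang, Liu, Lo and Zhang.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a $p$-adic field. The unitary dual of $\GL_n(F)$ has been known since the work of Tadi\'c \cite{Tad86}. For $G_n=\Sp_{2n}(F)$ or split $\SO_{2n+1}(F)$, one knows the unitary representations that are generic \cite{LMT04}, unramified \cite{Bar10,MT11}, or of corank at most four \cite{Tad23,LLW26}.

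Three recent results cover further families in every corank. Atobe and M\'inguez \cite{AM25} showed that in good parity, being unitary is the same as being of Arthur type. They, and independently Hazeltine, Jiang, Liu, Lo and Zhang \cite{HJLLZ25}, settled the representations induced from Arthur type with exponents below $\frac12$. Lo \cite[Theorem 1.2]{Lo26} treated purely bad parity, where the unitary representations are those of Arthur type and, for $\Sp_{2n}$, their inductions with $\abs^{1/2}$. This leaves the representations that mix the two parities and those with arbitrary real exponents. We treat all of them.

The letter $\rho$ always denotes a self-dual supercuspidal representation of a general linear group, and $\alpha_\rho$ is its reducibility point with the trivial representation of $G_0$. We call $\rho\abs^x$ \emph{good} if $x\in\alpha_\rho+\Z$. An irreducible representation $\pi$ of $G_n$ is \emph{weakly real} if the $\GL$-factors of its supercuspidal support all have the form $\rho\abs^x$ with $x\in\R$. It is \emph{of good parity} if they are all good. By \cite[Theorem 4.2]{Tad09}, every irreducible unitary representation is $\tau\rtimes\pi$, with $\tau$ and $\pi$ unitary and $\pi$ weakly real. So only the weakly real case needs attention.

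Let $u_\rho(a,b)$ be the generalized Speh representation with $b$ segments of length $a$.

\begin{defn}
A \emph{site} is a tuple $p=(\rho,a,b,s)$ with $a,b\in\Z_{>0}$, $0\le s\le\frac12$ and $\frac{a+b}2+s\notin\alpha_\rho+\Z$. It is \emph{central} if $s=0$, \emph{free} if $0<s<\frac12$, and a \emph{half site} if $s=\frac12$. Its \emph{neighbors} are
\[
N,S=(\rho,a,b\pm1,\tfrac12-s),\qquad E,W=(\rho,a\pm1,b,\tfrac12-s),
\]
and its \emph{corners} are the four tuples $(\rho,a\pm1,b\pm1,s)$. Tuples with $ab=0$ are omitted from all formulas.

An \emph{array} is a finitely supported function $\bn=(n_p)$ from sites to $\Z$ with values in $\{0,1\}$ on half sites. Let $\delta_p$ be the indicator function of $p$. Suppose that $n_p=-1$.
\begin{enumerate}[label=(\roman*)]
\item If $p$ is free, the \emph{flips} of $\bn$ at $p$ are $\bn\pm(\delta_N+\delta_S-\delta_E-\delta_W)$.
\item If $p$ is central, there is one flip. It adds $n_v+n_{v'}-1$ to the entry at each corner, where $v,v'$ are the neighbors which that corner shares with $p$. It also replaces $n_v$ by $1-n_v$ at each neighbor $v$ of $p$.
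\end{enumerate}
\end{defn}

\begin{defn}
A \emph{flip class} is a finite nonempty set $C$ of arrays with entries $\ge-1$ such that
\begin{enumerate}[label=(\roman*)]
\item if $\bn\in C$ and $n_p=-1$, then exactly one flip of $\bn$ at $p$ lies in $C$ (passing to it is \emph{the move at $p$});
\item any two members of $C$ are joined by a sequence of moves.
\end{enumerate}
Let $\pi_0$ be of Arthur type and of good parity. The pair $(C,\pi_0)$ is \emph{admissible} if every $\bn\in C$ satisfies the following.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} If $u_\rho(a,b)\rtimes\pi_0$ is reducible, then $\sum_t n_{(\rho,a,b,t)}$ is even.
\item\label{P2} If $n_{(\rho,a,b,s)}=-1$, then $\sum_{t>s}n_{(\rho,a,b,t)}$ is even when $u_\rho(a,b)\abs^{1/2}\rtimes\pi_0$ is irreducible, and odd otherwise.
\end{enumerate}
\end{defn}

Let $\cA$ be the Grothendieck ring of the representations of general linear groups supported on non-good $\rho\abs^x$, $x\in\R$, modulo the relations $\tau=\tau^\vee$. It is a polynomial ring, and it acts by $\rtimes$ on the Grothendieck groups of the $G_n$. Put
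\[
u_p=u_\rho(a,b)\abs^s\in\cA,\qquad u^{\bn}=\prod_pu_p^{n_p},\qquad \theta_C=\sum_{\bn\in C}u^{\bn}\in\operatorname{Frac}\cA .
\]

\begin{thm}\label{thm:main}
Let $C$ be a flip class, and let $\pi_0$ be of Arthur type and of good parity. Then $\theta_C\in\cA$, and $\theta_C\rtimes\pi_0$ is the class of an irreducible representation $\pi(C,\pi_0)$. The map $(C,\pi_0)\mapsto\pi(C,\pi_0)$ is a bijection from the admissible pairs onto the weakly real irreducible unitary representations of the groups $G_n$, $n\ge0$.
\end{thm}

Formula \eqref{eq:leading} and Remark \ref{rem:algorithm} translate between flip classes and Langlands data. For example, if $\alpha_\rho\in\Z$, then
\[
\rho\abs^{3/2}=\frac{u_{13}}{u_{12}}+\frac{u_{11}u_{22}}{u_{12}u_{21}}+\frac{u_{31}}{u_{21}}
\]
comes from a flip class with three members. Here $u_{ab}$ is attached to the central or half site with coordinates $(\rho,a,b)$.

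Lo's theorem is the case where $\pi_0$ is the trivial representation of $G_0$ and no free site occurs. Indeed, \ref{P1} and \cite[Lemma 4.7]{Lo26} then force the entries at half sites to vanish, except at $(\mathbf 1,1,1,\frac12)$ for $\Sp_{2n}$. No move is possible, so $C$ is a single non-negative array.

\begin{cor}\label{cor:Aubert}
The Aubert involution preserves the unitary dual of $G_n$.
\end{cor}

For other $\pi_0$, bad parity behaves very differently.

\begin{thm}\label{thm:isolated}
In each of the two series, for infinitely many $n$, the unitary dual of $G_n$ has an isolated point that is neither of good parity nor of Arthur type.
\end{thm}

This disproves parts (2) and (3) of \cite[Conjecture 1.1]{Tad22}. It also disproves \cite[Conjecture 1.1]{HJLLZ24}, which builds the unitary dual from Arthur type by unitary induction, complementary series and their limits: these operations produce only non-isolated points.

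Our starting point is Lo's Arthurization, which induces $\pi$ with Speh representations and follows the Langlands subquotient. We follow all subquotients at once. The proof of Theorem \ref{thm:main} has three steps.
\begin{enumerate}
\item We expand irreducible representations as Laurent polynomials in the $u_p$ with non-negative coefficients (Lemma \ref{lem:Laurent}).
\item We show that the irreducible representations whose exponents are all $\ge-1$ are exactly the $\pi(C,\pi_0)$ (Theorem \ref{thm:thin}). This is the main step.
\item We show that unitarity excludes exponents $\le-2$, and that the signature of $\pi(C,\pi_0)$ can be tested one move at a time (Propositions \ref{prop:admissible} and \ref{prop:unitary thin}).
\end{enumerate}

Several ideas come from elsewhere. Semisimplicity of unitary induction is the basic tool of \cite{AM25,Lo26}. Step (1) is a form of the Laurent property of the octahedron recurrence, and flips are modeled on the local moves of alternating sign matrices and dimers; see \cite{RR86,Spe07,HL10,KP14}. The valuations used in Step (2) adapt Jantzen's derivatives \cite[Lemma 3.1.3]{Jan14} and are analogues of invariants used for general linear groups in \cite{KKKO18,Cha22}. The deformations in Step (3) follow \cite{LMT04}.

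\subsection*{Structure of the paper}
Background is collected in \S\ref{sec:prelim}, and Step (1) occupies \S\ref{sec:Speh}. Step (2) is carried out in \S\S\ref{sec:der}--\ref{sec:thin} and Step (3) in \S\ref{sec:proof}. Theorem \ref{thm:isolated} is proved in \S\ref{sec:isolated}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We use $\times$ and $\rtimes$ for normalized parabolic induction. The segment $\Delta=\Delta_\rho[x,y]$ is the socle of $\rho\abs^x\times\rho\abs^{x-1}\times\dots\times\rho\abs^y$. It equals $\St(\rho,a)\abs^{e(\Delta)}$ with $a=x-y+1$ and $e(\Delta)=\frac{x+y}2$. An irreducible representation $\tau$ of a general linear group is a \emph{left part} of $\Pi$ if some $\tau\otimes\Pi'$ is a constituent of a Jacquet module of $\Pi$.

Tadi\'c's formula \cite{Tad95} says that the Jacquet modules of $\tau\rtimes\pi$ for the Levi subgroups $\GL_k\times G_m$ add up to
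\begin{equation}\label{eq:Tadic}
\sum(\tau_1\times\tau_3^\vee\times\tau_4)\otimes(\tau_2\rtimes\pi'),
\end{equation}
where $\tau_1\otimes\tau_2\otimes\tau_3$ and $\tau_4\otimes\pi'$ run over the constituents of the Jacquet modules of $\tau$ and $\pi$.

By \emph{duality} we mean the composite of the contragredient and the MVW functor \cite[Chapter 4]{MVW87}. It is exact and contravariant, and fixes irreducible representations. It sends $\tau\rtimes\pi$ to $\tau^\vee\rtimes\pi$ for irreducible $\tau,\pi$.

\subsection{Langlands classification}
Deleting the non-good summands from the enhanced $L$-parameter of $\pi$ gives its \emph{good part} $\pi_{\mathrm{good}}$.

\begin{thm}[{\cite[Theorem 3.1]{AM25}}]\label{thm:AM}
If $\pi$ is irreducible and unitary, then $\pi_{\mathrm{good}}$ is of Arthur type.
\end{thm}

From now on $\pi_0$ is of Arthur type and of good parity. It is unitary by \cite{Art13}. The ring $\cA$ is the polynomial ring over $\Z$ on the non-good segments, with $\Delta$ identified with $\Delta^\vee$. Define the \emph{norm} of a monomial $\prod\Delta_i$ to be $\sum\deg(\Delta_i)e(\Delta_i)^2$, where $\deg$ is the rank of the general linear group. It extends additively to Laurent monomials.

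\begin{lemma}\label{lem:basis}
The map $f\mapsto f\rtimes\pi_0$ identifies $\cA$ with the free abelian group on the weakly real irreducible representations $\pi$ with good part $\pi_0$. If $\phi_\pi=\phi_{\pi_0}+\sum(\phi_{\Delta_i}+\phi_{\Delta_i}^\vee)$, then $\pi$ corresponds to $\prod\Delta_i$ plus a combination of monomials of smaller norm.
\end{lemma}

\begin{proof}
Good segments commute with non-good ones, so any $\pi'$ embeds into $\tau\rtimes\pi'_{\mathrm{good}}$ with $\tau$ of non-good support. Hence \eqref{eq:Tadic} shows that all constituents of $(\prod\Delta_i)\rtimes\pi_0$ have good part $\pi_0$. This induction contains $\pi$ and is bounded by its standard module. The other constituents of the standard module have Langlands exponents of smaller length \cite[XI.2.13]{BW00}. So the map is unitriangular on each supercuspidal support.
\end{proof}

We call $f\in\cA$ \emph{simple} if it corresponds to an irreducible representation, and we do not distinguish the two. Sums of simple elements are called \emph{effective}. Multiplying by the class of a representation preserves effectivity.

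\subsection{Unitarity}
Weakly real irreducible representations are Hermitian, as their Langlands data show. For the first three facts below, see \cite[\S2]{MT11}.
\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} If $\tau$ and $\pi$ are unitary, so are all constituents of $\tau\rtimes\pi$.
\item\label{U2} An induced Hermitian form is definite only if the inducing form is. In particular, if $\tau,\pi$ are Hermitian and $\tau\rtimes\pi$ is irreducible and unitary, then $\tau,\pi$ are unitary.
\item\label{U3} Unitarity is constant along a continuous family of irreducible Hermitian induced representations. The constituents of a limit of such a unitary family are unitary.
\item\label{U4} If $\pi_k\to\pi$ in the unitary dual, then the supercuspidal supports converge. Along a subsequence, the characters converge to a finite sum of irreducible unitary characters that includes that of $\pi$ \cite[\S5]{Tad88}.
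\end{enumerate}

\section{Generalized Speh representations}\label{sec:Speh}

\subsection{Known results}
Put $A=\frac{a+b}2-1$ and $B=\frac{a-b}2$. The segments of $u_\rho(a,b)$ are $\Delta_\rho[B+i,-A+i]$ for $0\le i<b$. Its twists are called essentially Speh representations.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If $u_\rho(a,b)\abs^t\times u_{\rho'}(a',b')\abs^{t'}$ is reducible, then $\rho=\rho'$, $t-t'+A-A'\in\Z$ and
\[|t-t'|\ge1+\max(|A-A'|,|B-B'|);\]
see \cite[Theorem 1.1]{Tad14}. So the product is irreducible if one support contains the other. If $|t-t'|<\frac32$, it can reduce only when $(a,b)=(a',b')$ and $|t-t'|=1$.
\item\label{R2} Let the $\tau_i$ be essentially Speh and let $\pi_A$ be of Arthur type. Then $\tau_1\times\dots\times\tau_r\rtimes\pi_A$ is irreducible exactly when all $\tau_i\times\tau_j$, $\tau_i\times\tau_j^\vee$ $(i\ne j)$ and $\tau_i\rtimes\pi_A$ are \cite[Theorem 1.2]{BS25}.
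\item\label{R3} Let $\tau$ be essentially Speh and $\sigma$ supercuspidal. Then $\tau\rtimes\sigma$ is irreducible if every member of the support of $\tau$ induces irreducibly with $\sigma$. This is \cite[Theorem 1.2]{LT20}, whose additional condition holds by \ref{R1}.
\item\label{R4} If $\tau$ is essentially Speh with non-good support, then $\tau\rtimes\pi_0$ is irreducible. This follows from \ref{R3} and Jantzen's decomposition \cite[Theorem 9.3]{Jan97}; see also \cite[Theorem 5.3]{Ato22}.
\end{enumerate}

\begin{thm}[{\cite[Theorem 4.1]{AM25}, \cite[Theorem 1.3]{HJLLZ25}}]\label{thm:CS}
Let $\pi_A$ be of Arthur type, let $u_1,\dots,u_r$ be self-dual generalized Speh representations, and let $0<t_i<\frac12$. Then $u_1\abs^{t_1}\times\dots\times u_r\abs^{t_r}\rtimes\pi_A$ is unitary if and only if each $u$ with $u\rtimes\pi_A$ reducible occurs an even number of times among the $u_i$.
\end{thm}

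Central and free sites are called \emph{ordinary}. For an ordinary site $p=(\rho,a,b,s)$, write $u=u_\rho(a,b)$ and put
\[
U_p=u\abs^s\times u\abs^{-s},\qquad u_p^*=u\abs^{1-s}.
\]
By \cite{Tad86}, $U_p$ is irreducible and unitary, while $u\abs^{1-s}\times u\abs^{s-1}$ is not unitary for free $p$. The class of $U_p$ is $u_p^2$.

We also use Tadi\'c's determinantal formula (see \cite{LM14})
\begin{equation}\label{eq:det}
u_\rho(a,b)\abs^t=\det\big(\Delta_\rho[B+t+i,-A+t+j]\big)_{0\le i,j<b},
\end{equation}
where segments of length zero are $1$ and those of negative length are $0$. Dodgson's identity gives, for ordinary $p$ and for a half site $v$ respectively,
\begin{equation}\label{eq:T}
u_pu_p^*=u_Nu_S+u_Eu_W,\qquad u_v^2=u_Nu_S+u_Eu_W.
\end{equation}

\subsection{Laurent expansions}
A \emph{line} is a connected component of the set of sites under the neighbor relation. It is a copy of the grid $\Z_{>0}^2$. Two sites lie on the same line exactly when they have the same $\rho$ and their values of $A+s$ agree up to sign modulo $\Z$. Each $\rho$ has one \emph{bad line}, on which central and half sites alternate; its other lines consist of free sites. A \emph{diagonal} is the set of sites of a line with a given value of $B$.

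\begin{lemma}\label{lem:Laurent}
\begin{enumerate}[label=(\alph*)]
\item The $u_p$ are pairwise non-associate primes of $\cA$.
\item The $u^\bn$ form a $\Z$-basis of a ring $\cL\supset\cA$, with non-negative structure constants.
\item If $\bn\ge0$, then $u^\bn$ is simple. Every effective element has non-negative coefficients in the basis $\{u^\bn\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The monomial of largest norm in $u_p$ is the product of its $b$ segments. Taking such leading monomials is a bijection from arrays to Laurent monomials in the segments. Indeed, for fixed $\rho,a$, let $m(e)$ be the exponent of $\St(\rho,a)\abs^e$, doubled if $e=0$. The inverse is
\begin{equation}\label{eq:leading}
n_{(\rho,a,b,s)}=\begin{cases}
m(\frac{b-1}2+s)-m(\frac{b+1}2-s)&\text{if }0<s<\frac12,\\[2pt]
\lfloor \frac12m(\frac{b-1}2)\rfloor-\lceil\frac12 m(\frac{b+1}2)\rceil&\text{if }s=0,\\[2pt]
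m(\frac b2)\bmod 2&\text{if }s=\frac12.
\end{cases}
\end{equation}
In particular, the $u^\bn$ are linearly independent.

The longest segment in \eqref{eq:det} occurs once, with cofactor $\pm u_\rho(a-1,b-1)\abs^t$. By induction this cofactor is a unit or a prime, and leading monomials show that in the second case it does not divide $u_p$. This proves (a).

By \eqref{eq:T}, the span $\cL$ is a ring with non-negative structure constants. We show that $\Delta=\St(\rho,a)\abs^e\in\cL$ by induction on $e\ge0$, with $\pm e$ in a fixed coset of $\frac12\Z$. If $e=0$, then $\Delta$ is one of the $u_p$. Otherwise $e=s+\frac{b-1}2$ for a site $q=(\rho,a,b,s)$ with $s>0$. Then $\Delta$ is an entry of the determinant for $u_q$, and the other entries have smaller $|e|$. Its cofactor is $u_S$, where $S$ is the southern neighbor of $q$. This is a unit of $\cL$, which proves (b).

The first claim of (c) follows from \ref{R1}, \ref{R2} and \ref{R4}. For the second, clear denominators; the coefficients become multiplicities.
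\end{proof}

The \emph{terms} of $f\in\cL$ are the arrays with nonzero coefficient, and $f\le g$ refers to coefficients. Let $D(f)$ be the set of sites where some term is negative, and put $D(C)=D(\theta_C)$. We call $f$ \emph{thin} if its terms have entries $\ge-1$. A simple $\pi$ has a unique term $\bn(\pi)$ of largest norm, which determines $\pi$. It is given by \eqref{eq:leading}, with $m(e)$ the multiplicity of $\rho\abs^e\otimes S_a$ in $\phi_\pi$.

\begin{lemma}\label{lem:polar}
\begin{enumerate}[label=(\alph*)]
\item Let $p_1,\dots,p_k$ be free sites on one diagonal, repetitions allowed, and let $\bm\ge0$ vanish at each $p_i$. Then $u_{p_1}^*\cdots u_{p_k}^*u^\bm$ is simple.
\item Let $\pi$ be simple and $p$ free. There is a product $M$ of elements $u_q^2$, with $q\ne p$ ordinary, such that every constituent of $M\pi$ is $(u_p^*)^ku^\bm$ with $k\ge0$, $\bm\ge0$ and $km_p=0$.
\item Let $\pi$ be simple and thin, and let $\bn$ be a term with $n_p=-1$. Then some flip of $\bn$ at $p$ is a term. If $p$ is central, it has the same coefficient as $\bn$.
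\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \ref{R1}, \ref{R2} and \ref{R4}. For (b), choose $M$ so that every term $\bn$ of $M\pi$ is non-negative away from $p$ and has $n_N,n_S\ge-n_p$. Since $\bn(u_p^*)=\delta_N+\delta_S-\delta_p$, each constituent has the same leading term as one of the listed simple elements. For free $p$, (c) follows from (b), because $k\le1$.

Let $p$ be central. Let $\cL^+$ be the span of the $u^\bn$ with $n_p\ge0$, and put $P=u_Nu_S-u_Eu_W$. The ring $\cL^+/u_p\cL^+$ is free over the Laurent ring in the other ordinary variables. So by \eqref{eq:T}, no $u_v$ with $v$ a half site is a zero divisor in it. If $v$ is a neighbor of $p$, then $u_v^2$ becomes the product of the variables at the two corners next to $v$. Hence $\varphi=u_Eu_W/(u_Nu_S)$ is defined in this quotient, $\varphi^2=1$, and multiplication by $\varphi$ performs the flip at $p$.

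Let $\mathcal O$ be the ring obtained from $\cL^+$ by inverting $P$ and all $u_v$ with $v$ a half site. It contains $u_p^*$, since $Pu_p^*=(u_N^2u_S^2-u_E^2u_W^2)/u_p\in\cL^+$. The induction in Lemma \ref{lem:Laurent}(b) divides by $u_p$ only for $\Delta=\St(\rho,a)\abs^{(b+1)/2}$. At that step we may instead use the determinant for $u_p^*$, in which $\Delta$ has cofactor $u_S$. Thus $\cA\subset\mathcal O$. It follows that the image $g$ of $u_p\pi$ in the quotient is killed by a power of $1-\varphi$. As $(1-\varphi)^2=2(1-\varphi)$, we get $\varphi g=g$.
\end{proof}

\subsection{First properties of flip classes}
If $p\in D(C)$, then $u_p\theta_C$ is a sum of elements $\theta_{C'}$ with $D(C')\subset D(C)\setminus\{p\}$. They correspond to the components of $C$ when moves at $p$ are forbidden.

Call two distinct ordinary sites \emph{independent} if they lie on different lines, or are free and not neighbors.

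\begin{lemma}\label{lem:cube}
Suppose that $\bn\in C$ has entry $-1$ at $k$ pairwise independent sites. Then the moves at these sites generate a $k$-dimensional cube in $C$. A move at one of them does not alter the change of entries made by the move at another. In particular, $C$ is a product of flip classes supported on single lines.
\end{lemma}

\begin{proof}
It suffices to take $k=2$. The claim is clear if one site is central, since its flip is unique. Otherwise the arrays generated form a finite connected subset of $\Z^2$ in which each point has exactly one horizontal and one vertical neighbor. Take a point of the top row and its horizontal neighbor. Their vertical neighbors lie below them, and the resulting unit square is the whole set.
\end{proof}

The Aubert involution \cite{Aub95} commutes with induction on Grothendieck groups, preserves Arthur type \cite[Appendix A]{Xu17}, and sends $u_\rho(a,b)$ to $u_\rho(b,a)$. So in any statement about simple elements we may \emph{transpose}, that is, exchange $a$ and $b$ and replace $\pi_0$ by its Aubert dual. Transposition preserves flip classes and admissibility.

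\section{Derivatives along a segment}\label{sec:der}

\subsection{A valuation}
Fix a non-good segment $\Delta=\Delta_\rho[x,y]$ with $x+y<0$, and variables $z_y,\dots,z_x$. For an irreducible representation $\tau$ of a general linear group, let $w(\tau)$ be the monomial recording its support if $\tau$ is generic and supported in $\Delta$, and $0$ otherwise. By heredity of Whittaker models, $w$ is a ring homomorphism. Put
\[
\cD(\pi)=\sum w(\tau)\,\pi',
\]
the sum being over the constituents $\tau\otimes\pi'$ of the Jacquet modules of $\pi$. By \eqref{eq:Tadic}, $\cD\colon\cA\to\cA[z_y,\dots,z_x]$ is a ring homomorphism. Let $\nu(f)=\nu_\Delta(f)$ be the degree of $\cD(f)$ in $z_y$. Then $\nu(fg)=\nu(f)+\nu(g)$, so $\nu$ extends to $\cL$.

Let $\cF_k$ be the set of products of $k$ segments $\Delta_\rho[x',y]$ with $y\le x'\le x$. These are irreducible, generic, and determined by their supports. Ordering segments by their lower ends gives the following.
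\begin{enumerate}[label=$(\dagger)$]
\item\label{dagger} If the support of an irreducible $\tau$ contains $\rho\abs^y$ exactly $k$ times and no $\rho\abs^{y-j}$ with $j\in\Z_{>0}$, then $\tau$ has a left part that is a product of $k$ segments ending in $\rho\abs^y$.
\end{enumerate}

\begin{lemma}\label{lem:val}
\begin{enumerate}[label=(\alph*)]
\item Let $\tau\in\cF_k$, and let $\pi'$ be simple with $\nu(\pi')=0$. Then the socle of $\tau\rtimes\pi'$ is irreducible and has multiplicity one. If $\tau=\Delta^k$, it is the only constituent with $\nu=k$.
\item A simple $\pi$ with $\nu(\pi)=k$ embeds into some $\tau\rtimes\pi'$ as in \textup{(a)}.
\item If the $\pi_j$ are distinct and simple and $c_j\ne0$, then $\nu(\sum c_j\pi_j)=\max\nu(\pi_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The support of $\tau^\vee$ does not contain $\rho\abs^y$. So the part of $\cD(\tau\pi')$ of degree $k$ in $z_y$ is $w(\tau)\cD(\pi')$, and the coefficient of $w(\tau)$ is $\pi'$. Frobenius reciprocity gives the first claim. A constituent with $\nu=k$ has a left part $\tau'\in\cF_k$ by \ref{dagger}, and $w(\tau)$ divides $w(\tau')$. If $\tau=\Delta^k$, this forces $\tau'=\tau$.

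(b) Among the monomials of $\cD(\pi)$ of degree $k$ in $z_y$, take any $z^\gamma$ of least total degree. By \ref{dagger} and minimality, every left part of $\pi$ with support $\gamma$ lies in $\cF_k$. Hence $\pi\hookrightarrow\tau\rtimes\pi'$ with $\tau\in\cF_k$, $w(\tau)=z^\gamma$ and $\pi'$ simple. If $\nu(\pi')>0$, the same argument for $\pi'$ would give $\nu(\pi)>k$.

(c) Let $k=\max\nu(\pi_j)$. Choose $z^\gamma$ of degree $k$ in $z_y$, of least total degree among those occurring in some $\cD(\pi_j)$. By the proofs of (a) and (b), its coefficient in $\cD(\pi_j)$ is zero or a simple element that determines $\pi_j$. These coefficients cannot cancel.
\end{proof}

By (c) and Lemma \ref{lem:Laurent}(c), $\nu(f)$ is the maximum of $\nu(u^\bn)$ over the terms of $f$.

\subsection{The valuation of a site}
For an ordinary site $p=(\rho,a,b,s)$, put
\[
\Delta_p=\St(\rho,a)\abs^{s-\frac{b+1}2}=\Delta_\rho[B_p+s-1,-A_p+s-1],\qquad \nu_p=\nu_{\Delta_p}.
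\]
By \cite{KL12}, the generic left parts of $u_\rho(a',b')\abs^t$ are the segments $\Delta_\rho[B'+t,y']$ with $y'\ge-A'+t$. Comparing ends gives
\begin{equation}\label{eq:cone}
\nu_p(u_q)=0\quad\text{unless $q$ is on the line of $p$, $A_q>A_p$ and $B_q<B_p$.}
\end{equation}
Conversely, $\nu_p(u_q)=1$ if these conditions hold, $p$ is free and $A_q=A_p+\frac12$. A site is \emph{above} $p$ if it is on the same line, with the same $a$ and a larger $b$.

\begin{lemma}\label{lem:top}
Let $\pi$ be simple, with $\nu_r(\pi)=0$ for every ordinary site $r$ above $p$. Then $u_p\pi$ has exactly one constituent, counted with multiplicity, on which $\nu_p$ takes the value $\nu_p(\pi)$.
\end{lemma}

\begin{proof}
We first show that $u_p\pi$ is simple when $b$ is large compared with $a$ and the exponents in the support of $\pi$. We use induction on the degree of $\pi$. If all non-good segments of $\pi$ have $e=0$, Lemma \ref{lem:Laurent}(c) applies. Otherwise let $\Delta$ be one with the most negative $e$. Then $\nu_\Delta(\pi)>0$, and we have $\pi\hookrightarrow\tau\rtimes\pi'$ as in Lemma \ref{lem:val}(b). By \ref{R1}, both representations $u_\rho(a,b)\abs^{\pm s}\rtimes\pi$ embed into $\tau\rtimes(u_p\pi')$. Here $u_p\pi'$ is simple, and $\nu_\Delta(u_p\pi')=0$ because $B_p$ is very negative. So they have the same irreducible socle, of multiplicity one. By duality it is also a quotient, and they are irreducible.

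We now use descending induction on $b$. Let $r$ be the first ordinary site above $p$. Since $\nu_r(u_r\pi)=0$, the lemma for $r$ says that $u_r\pi$ is simple. Put $k=1$ if $p$ is free and $k=2$ if $p$ is central. The Langlands data show that $u_r\rtimes\pi_0\hookrightarrow\Delta_p^k\rtimes(u_p\rtimes\pi_0)$. By Lemma \ref{lem:val}(a), $\Delta_p^ku_p=u_r+g$ with $\nu_p(g)<k$. Hence $\Delta_p^ku_p\pi$ has exactly one constituent of valuation $k+\nu_p(\pi)$. Each constituent of $u_p\pi$ of valuation $\nu_p(\pi)$ contributes at least one.
\end{proof}

\begin{lemma}\label{lem:socle}
Let $p,q$ be ordinary sites. Suppose that they are on different lines, or that $A_q\le A_p$ and $B_q<B_p$, or that $A_q>A_p$ and $B_q=B_p$. If $\pi$ is simple, every irreducible subrepresentation $Y$ of $U_q\rtimes\pi$ has $\nu_p(Y)=\nu_p(\pi)$.
\end{lemma}

\begin{proof}
Put $k=\nu_p(\pi)$ and $\Delta_p=\Delta_\rho[x,y]$. By \eqref{eq:cone}, $\nu_p(Y)\le k$. Write $\pi\hookrightarrow\tau\rtimes\pi'$ with $\tau\in\cF_k$. In the first and third cases $U_q$ commutes with $\tau$ by \ref{R1}, so $\tau$ is a left part of $Y$.

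In the second case, some constituent $Z$ of $U_q\times\tau$ is a left part of $Y$. A factor $u_\rho(a_q,b_q)\abs^t$ of $U_q$ with exponents in $y+\Z$ satisfies $-A_q+t>y$ and $B_q+t\le x$. By \ref{dagger}, $Z$ has a left part $\tau'$ that is a product of $k$ segments ending in $\rho\abs^y$. Since $\tau'$ is generic, it is a constituent of a product of generic left parts of the factors of $U_q\times\tau$. Its exponents are therefore at most $x$, and $\tau'\in\cF_k$.
\end{proof}

\section{Flip classes are irreducible}\label{sec:thin}

\begin{thm}\label{thm:thin}
The thin simple elements of $\cA$ are exactly the $\theta_C$ with $C$ a flip class.
\end{thm}

\subsection{The inductive step}
For a finite set $D$ of ordinary sites, let $D^+$ consist of $D$, the neighbors of its members, and the corners of its central members. Call $p\in D$ \emph{outer} if $A_p$ is maximal among the members of $D$ on its line. Call a pair $(p,q)$ in $D$ \emph{suitable} if
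\begin{itemize}
\item $p$ is outer, and $q$ is on another line or has $B_q<B_p$; or
\item $D$ lies on one diagonal and $A_q>A_p$.
\end{itemize}
If $|D|\ge2$, a suitable pair exists, possibly after transposing. If $D$ does not lie on one diagonal, $p$ can be any prescribed outer site.

\begin{lemma}\label{lem:step}
Let $(p,q)$ be suitable, and let the terms of $0\ne\theta\in\cL$ be supported in $D^+$. Suppose that $u_p\theta$ and $u_q\theta$ are effective, and that the constituents of $u_p\theta$ have all coefficients $\le1$. Then $\theta\in\cA$. Let $\pi$ be a simple element occurring in $\theta$ with $\nu_p(\pi)=\nu_p(\theta)$. Then $\pi\le\theta$, and every constituent of $u_q^2\pi$ has valuation $\nu_p(\theta)$.
\end{lemma}

\begin{proof}
Since $u_p$ and $u_q$ are coprime, $\theta\in\cA$. Write $\theta=\sum c_j\pi_j$ with distinct simple $\pi_j$ and $c_j\ne0$. Call a simple element or a term \emph{top} if $\nu_p$ takes the value $\nu_p(\theta)$ on it. By \eqref{eq:cone}, $\nu_p(u_p)=\nu_p(u_q)=0$.

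Let $r$ be an ordinary site above $p$. On the line of $p$, the sites of $D^+$ all have $A\le A_r$ or all have $B\ge B_r$, according to the type of the suitable pair. So $\nu_r(\theta)=0$ by \eqref{eq:cone}, and $\nu_r(\pi_j)=0$ by Lemma \ref{lem:val}(c). By Lemma \ref{lem:top}, for each top $\pi_j$ the product $u_p\pi_j$ has a single top constituent $X_j$. The $X_j$ are distinct, since $X_i=X_j$ would give $\nu_p(\pi_i-\pi_j)<\nu_p(\theta)$. Thus $c_j$ is the multiplicity of $X_j$ in $u_p\theta$. We conclude that $c_j>0$ for top $\pi_j$, and that the top terms of $\pi$ have coefficient one.

It follows that each top constituent of $U_q\rtimes\pi$ has multiplicity one and is a constituent of $u_q^2\theta$. By Lemma \ref{lem:socle}, each irreducible subrepresentation is top. By duality it is also a quotient, so it splits off. Hence $U_q\rtimes\pi$ is semisimple and all its constituents are top. Therefore $u_q^2\pi\le u_q^2\theta$.
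\end{proof}

\subsection{Specialization to a bad line}\label{subsec:special}
Let $\ell$ be the bad line of $\rho$ and let $0<\epsilon<\frac14$. Replacing $s=0$ by $\epsilon$ and $s=\frac12$ by $\frac12-\epsilon$ identifies $\ell$ with a free line $\ell_\epsilon$. We keep the names of the sites, using $r$ for central sites of $\ell$ and $v$ for half sites.

An element $f\in\cA$ with terms supported on $\ell_\epsilon$ is the class of $\tau\abs^\epsilon$ for a unique virtual representation $\tau$ with exponents in $\alpha_\rho+\frac12+\Z$. The class $\bar f\in\cA$ of $\tau$ is the \emph{specialization} of $f$. This is a ring homomorphism that sends each variable to its namesake and $u_v^*$ to $u_v$. If $f$ is simple, then $\tau$ is an irreducible representation, because $\tau\abs^\epsilon\otimes\pi_0$ is the part of the Jacquet module of $f\rtimes\pi_0$ with that support.

By Lemma \ref{lem:cube}, the moves at the sites $v$ partition a flip class $\widetilde C$ on $\ell_\epsilon$ into cubes. So $\theta_{\widetilde C}$ is a sum of elements
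\begin{equation}\label{eq:Y}
Y^\bk=\prod_ru_r^{k_r}\prod_{k_v\ge0}u_v^{k_v}\prod_{k_v=-1}u_v^*,\quad\text{which specialize to}\quad\prod_ru_r^{k_r}\prod_vu_v^{|k_v|}.
\end{equation}
Here all entries of $\bk$ are $\ge-1$.

\begin{lemma}\label{lem:lift}
Let $C=\{\bn,\bn'\}$ be a flip class on $\ell$ with $D(C)=\{p\}$. Then $\theta_C$ is the specialization of $\theta_{\widetilde C}$ for a flip class $\widetilde C$ on $\ell_\epsilon$, whose moves occur at $p$ and at some of its neighbors.
\end{lemma}

\begin{proof}
Obtain $\bk$ from $\bn$ by changing the signs of the entries at $E,W$. Obtain $\bk'$ from $\bn'$ by doing so at $N,S$. Each of $Y^\bk$ and $Y^{\bk'}$ is a cube with exactly one term having entry $-1$ at $p$. From the first of these terms to the second, the entries at $N,S$ fall by one and those at $E,W$ rise by one. At the corner $c$ between $N$ and $E$, their entries are $n_c+n_E$ and $n'_c+n'_N$, which are equal. The other corners are similar. So the two cubes are joined by one flip at $p$, and their union is a flip class. It has the required specialization by \eqref{eq:Y}.
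\end{proof}

\subsection{Proof of Theorem \ref{thm:thin}}
We prove three statements by induction on $|D|$, for all $\pi_0$ at once.
\begin{enumerate}[label=(\alph*)]
\item If $D(C)=D$, then $\theta_C$ is simple.
\item A thin simple $\pi$ with $D(\pi)=D$ equals some $\theta_C$.
\item In (b), if $p\in D$ is free and outer, then $\nu_p$ takes at most two values on $C$.
\end{enumerate}
We run the induction first for sets of free sites, and then for all $D$.

\smallskip\noindent\emph{Proof of \textup{(a)}.}
It suffices to find a simple $\pi\le\theta_C$, because its terms are closed under the moves of $C$ by Lemma \ref{lem:polar}(c). Entries outside $D^+$ are constant on $C$, so after dividing by a monomial we may assume that they vanish. If $D$ is empty or is one free site, use Lemma \ref{lem:polar}(a). If $D$ is one central site, then $\theta_C$ is effective by Lemma \ref{lem:lift} and the first run of the induction. If $|D|\ge2$, use Lemma \ref{lem:step}, whose hypotheses hold by induction.

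\smallskip\noindent\emph{Proof of \textup{(b)} and \textup{(c)}.}
If $D$ has no free site, then $\pi$ is a sum of elements $\theta_C$ by Lemma \ref{lem:polar}(c), and (a) applies. Otherwise let $p\in D$ be free and outer, and let $\nu_p'$ be the valuation obtained by transposing the definition of $\nu_p$. The values found in \eqref{eq:cone} and just after it show the following.
\begin{enumerate}[label=$(\ddagger)$]
\item\label{ddagger} Flips at $D\setminus\{p\}$ preserve $\nu_p$ and $\nu'_p$. A flip at $p$ changes $(\nu_p,\nu_p')$ by $\pm(1,-1)$.
\end{enumerate}

Suppose that $D$ lies on one diagonal, and let $\bn=\bn(\pi)$. If $n_r=-1$, the flip at $r$ that is a term of $\pi$ has smaller norm. So it lowers the entries north and south of $r$, and these entries are positive. Distinct $r$ have distinct such neighbors. Hence $\bn$ is the leading term of a simple element $u^\bm\prod_{n_r=-1}u_r^*$ of Lemma \ref{lem:polar}(a). This gives (b), and \ref{ddagger} gives (c).

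In the remaining case we may assume that $(p,q)$ is suitable for some $q$, since by \ref{ddagger} transposition does not affect (c). Join two terms of $\pi$ when one is a flip of the other. Let $\theta$ be the part of $\pi$ on the component of $\bn(\pi)$. Write $\theta=u^\bm\theta'$, with $\bm\ge0$ supported outside $D^+$ and $\theta'$ supported in $D^+$. By induction the constituents of $u_p\pi$ and $u_q\pi$ are flip classes. These are connected, so $u_p\theta'$ and $u_q\theta'$ are also sums of flip classes with fewer denominators. Thus Lemma \ref{lem:step} applies to $\theta'$.

Let $\pi'$ be the simple element with the same leading term as $\theta'$. It occurs in $\theta'$, and $\pi$ is a constituent of $u^\bm\pi'$. Therefore
\[
u^\bm\theta'\le\pi\le u^\bm\pi'.
\]
This shows that $\nu_p(\pi')=\nu_p(\theta')$, so $\pi'\le\theta'$ by Lemma \ref{lem:step}. Both inequalities are then equalities, and we may assume that $\pi=\pi'=\theta'$.

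Put $k=\nu_p(\pi)$. Each constituent of $u_q^2\pi$ has valuation $k$ by Lemma \ref{lem:step}. By induction and \ref{ddagger}, $\nu_p$ takes only the values $k,k-1$ on its terms. This proves (c). Since the terms of $\pi$ are connected, $\nu_p+\nu_p'$ is constant on them. Also $\nu_p$ is constant on each constituent of $u_p\pi$. Lemma \ref{lem:top} and its transpose apply because $p$ is outer. They show that $u_p\pi$ has just one constituent for each value of $\nu_p$. So all coefficients of $\pi$ are one.

Finally, no term has both its flips at a site $r\in D$ among the terms. For $r\neq p$ they would lie in the same constituent of $u_p\pi$, and for $r=p$ their valuations would differ by two. Together with Lemma \ref{lem:polar}(c), this proves (b). \qed

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The signature of a flip class}

\begin{lemma}\label{lem:edge}
Suppose that $D(C)$ is empty or is one free site. Then $\pi=\pi(C,\pi_0)$ is unitary if and only if $(C,\pi_0)$ is admissible.
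\end{lemma}

\begin{proof}
All deformations below stay irreducible by \ref{R1}, \ref{R2} and \ref{R4}, so \ref{U3} applies. If $D(C)=\emptyset$, lower the exponents $\frac12$ slightly and absorb the central factors into $\pi_A$. Theorem \ref{thm:CS} and \ref{R2} then give exactly \ref{P1}.

Let $D(C)=\{p\}$, $p=(\rho,a,b,s)$ and $u=u_\rho(a,b)$. Then $\pi=u_p^*u^\bm$ with $\bm\ge0$ and $m_p=0$. Applying the first case to the constituents of $U_p\rtimes\pi$ shows that \ref{P1} is necessary, so assume it. The two arrays of $C$ have opposite parities at each neighbor of $p$. Hence
\begin{equation}\label{eq:neighbors}
u_\rho(a,b\pm1)\rtimes\pi_0\quad\text{and}\quad u_\rho(a\pm1,b)\rtimes\pi_0\quad\text{are irreducible.}
\end{equation}
It follows that $\pi^\flat=u_pu^\bm$ satisfies \ref{P1} and is unitary. Let $k$ be the number of factors $u\abs^t$ of $u^\bm$ with $s<t\le\frac12$.

Suppose first that $u\abs^{1/2}\rtimes\pi_0$ is irreducible. In both $\pi$ and $\pi^\flat$, move these $k$ exponents to a common $t\in(s,\frac12)$. Remove them in pairs $u\abs^t\times u\abs^{-t}$ using \ref{U1} and \ref{U2}. This reduces us to $k\le1$. If $k=0$, lowering $1-s$ to $s$ deforms $\pi$ to $\pi^\flat$, so $\pi$ is unitary. If $k=1$, raise $t$ to $1-s$. The result is irreducibly induced from the non-unitary $u\abs^{1-s}\times u\abs^{s-1}$ and a Hermitian representation. So $\pi$ is not unitary, by \ref{U2}.

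Now suppose that $u\abs^{1/2}\rtimes\pi_0$ is reducible. Then $u\abs^{1/2}$ has good support. Put $V=u_\rho(a,b+1)\times u_\rho(a,b-1)$. By Dodgson's identity, \eqref{eq:neighbors} and \ref{R2}, the representation $u\abs^{1/2}\times u\abs^{1/2}\rtimes\pi_0$ has length two, and $V\rtimes\pi_0$ is a constituent. Hence $u\abs^{1/2}\rtimes\pi_0$ has a constituent $\pi_1$ with
\[
u\abs^{1/2}\rtimes\pi_1\cong V\rtimes\pi_0 .
\]
As $u\abs^t\rtimes\pi_0$ is irreducible for $0\le t<\frac12$, the representation $\pi_1$ is unitary. It has good parity, so it is of Arthur type by Theorem \ref{thm:AM}. The representations $V\rtimes\pi$ and $V\rtimes\pi^\flat$ are irreducible, and are unitary exactly when $\pi$ and $\pi^\flat$ are. They arise from $\pi$ and $\pi^\flat$ by replacing $\pi_0$ with $\pi_1$ and adding a factor $u\abs^{1/2}$. The preceding paragraph applies to them with $k+1$ in place of $k$. So $\pi$ is unitary exactly when $k$ is odd.
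\end{proof}

\begin{prop}\label{prop:admissible}
For any flip class $C$, the representation $\pi=\pi(C,\pi_0)$ is unitary if and only if $(C,\pi_0)$ is admissible.
\end{prop}

\begin{proof}
Let $D=D(C)$, which we may assume nonempty. For $D'\subset D$, let $\Pi_{D'}$ be induced from $\pi$ and the $U_q$, $q\in D'$, with its induced Hermitian form. By Theorem \ref{thm:thin}, its constituents correspond to the components of $C$ when moves at $D'$ are forbidden. They are distinct and Hermitian, so $\Pi_{D'}$ is their orthogonal direct sum.

We claim that $\pi$ is unitary if and only if all constituents of all $\Pi_{D\setminus\{p\}}$, $p\in D$, are. One direction is \ref{U1}. For the other, note that the summands of $\Pi_D=U_p\rtimes\Pi_{D\setminus\{p\}}$ are indexed by $C$, and the form is definite on each. Two summands related by a move at $p$ are induced from the same summand of $\Pi_{D\setminus\{p\}}$, so they have the same sign. As $C$ is connected, $\Pi_D$ is definite, and \ref{U2} proves the claim.

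Multiplying by $u_q^2$ changes no parity. So the claim reduces us to $D=\{p\}$, and Lemma \ref{lem:edge} proves the proposition whenever $D$ consists of free sites.

Let $D=\{p\}$ with $p$ central. Apply Lemma \ref{lem:lift} on the line of $p$ with $\epsilon$ small, leaving the other lines unchanged. The representations $\pi(\widetilde C,\pi_0)$ form an irreducible family that equals $\pi$ at $\epsilon=0$. Thus $\pi$ is unitary exactly when $(\widetilde C,\pi_0)$ is admissible. Condition \ref{P1} is the same for $\widetilde C$ as for $C$, and so is \ref{P2} at $p$. At a neighbor of $p$, \ref{P2} holds automatically: the sum is zero, and the induction is irreducible by \ref{R4}.
\end{proof}

\subsection{Exhaustion}

\begin{prop}\label{prop:unitary thin}
A unitary simple element $\pi$ is thin.
\end{prop}

\begin{proof}
Suppose that some term has entry $\le-2$ at $p=(\rho,a,b,s)$, and put $u=u_\rho(a,b)$. If $p$ is free, then \ref{U1} and Lemma \ref{lem:polar}(b) give a unitary $(u_p^*)^ku^\bm$ with $k\ge2$. By \ref{U2}, $u\abs^{1-s}\times u\abs^{s-1}$ would be unitary, which is false.

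Let $p$ be central. Inducing with copies of $u$ and of the $U_q$, $q\ne p$, and passing to a constituent, we may assume that $D(\pi)=\{p\}$ and that the least entry at $p$ is $-2$. Then $u\rtimes\pi$ has a unitary constituent $\pi'$ that is thin with $D(\pi')=\{p\}$.

For all small $t,t'>0$, the representation $u\abs^t\times u\abs^{t'}\rtimes\pi$ is irreducible by \cite[Proposition 3.2]{Tad09}. Indeed, the $\GL$-factor is irreducible, and modulo $\Z$ its exponents avoid those of its dual and those of $\pi$. This representation is unitary for $t=t'$, hence for all small $t,t'$. Letting $t'\to0$ shows that $u\abs^t\rtimes\pi'$ is unitary. Now $\pi'$ and $u\abs^t\rtimes\pi'$ come from flip classes whose sums in \ref{P2} at $p$ differ by one. This contradicts Proposition \ref{prop:admissible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:Aubert}]
The representation $\pi(C,\pi_0)$ exists by Theorem \ref{thm:thin}. It determines $(C,\pi_0)$ by Lemmas \ref{lem:basis} and \ref{lem:Laurent}. Every weakly real irreducible unitary representation has this form, by Theorem \ref{thm:AM}, Proposition \ref{prop:unitary thin} and Theorem \ref{thm:thin}. Proposition \ref{prop:admissible} finishes the proof of the theorem. The corollary follows because transposition preserves admissibility, and the involution preserves unitarity for general linear groups \cite{Tad86}.
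\end{proof}

\begin{remark}\label{rem:algorithm}
The theorem gives a finite test on Langlands data. If $\pi$ is thin, its flip class is generated from $\bn(\pi)$ without choices. At $\bn(\pi)$, each move at a free site lowers the entries at $N,S$. After a move at $q$, the move at a free site $p$ is reversed if $p=q$, raises $n_q$ if $p$ is a neighbor of $q$, and is otherwise unchanged. Apply these rules to any $\pi$, stopping if they produce more arrays than there are terms in the product of its segments. Then $\pi$ is thin exactly when the result is a flip class with leading term $\bn(\pi)$. The reducibilities in \ref{P1} and \ref{P2} can be computed by \cite{Ato22}.
\end{remark}

\section{Isolated representations not of Arthur type}\label{sec:isolated}

We work on the bad line $\ell$ of the trivial character $\rho$. We describe a pattern that occurs in a flip class, is inherited by one factor of a product, and never occurs in a specialization.

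\subsection{Twisted arrays}
Fix a central site with $a,b\ge7$, and use it as the origin of coordinates $(i,j)$ on $\ell$. Call a site a \emph{vertex} if $i,j$ are even, a \emph{face} if they are odd, and an \emph{edge} otherwise. The edges are the half sites. The \emph{marked} sites are
\begin{itemize}
\item the vertices with $|i|,|j|\le4$, except $(0,0)$;
\item the faces with $|i|,|j|\le5$, except the four faces $(\pm5,\pm5)$;
\item the edges next to a marked vertex.
\end{itemize}
An edge is \emph{inner} if both its vertices are marked. Inner edges connect the marked vertices, and the marked faces are those next to inner edges. Every marked edge is next to a marked face.

\begin{defn}
An array on $\ell$ is \emph{twisted} if it is $0$ at $(0,1),(0,2),\dots,(0,5)$, is $1$ on the other marked edges, and is $-1$ on the other marked vertices and faces.
\end{defn}

A twisted array satisfies
\begin{equation}\label{eq:vertex}
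2n_r+\sum_{v\text{ next to }r}n_v=2\qquad\text{for every marked vertex }r,
\end{equation}
and flips at faces preserve this. Its vanishing marked edges form a path in the column $i=0$. Flipping at $(1,1),(1,3),(1,5)$, or at their mirror images, reroutes the path so that it meets marked vertices only in the column $i=2$, or only in $i=-2$. An edge avoids one of these three columns. Hence:
\begin{enumerate}[label=(F)]
\item\label{F} Given an inner edge $v$, flips at marked faces lead to an array that is $1$ on all edges at the two vertices of $v$, and so is $-1$ at all four neighbors of $v$.
\end{enumerate}

\begin{lemma}\label{lem:exist}
Some flip class on $\ell$ contains a twisted array.
\end{lemma}

\begin{proof}
Take the twisted array that is $1$ at the unmarked sites with $|i|,|j|\le6$ and $0$ outside this box. Let each edge of the box with entry $0$ point at two opposite neighbors; initially the three such edges point vertically. For a central site $r$ of the box, let $c_r$ count the edges pointing at $r$. Then $2n_r-c_r$ is $-2$ for marked $r$ and is non-negative otherwise.

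If $n_p=-1$, then $p$ is marked and no edge points at $p$. After the flip at $p$, let each neighbor that has become $0$ point at the two corners of $p$ next to it. This preserves every $2n_r-c_r$. So all arrays reached by flips have entries $\ge-1$. They are determined by the states of the edges of the box, so they are finite in number.
\end{proof}

\begin{lemma}\label{lem:inherit}
Let $C_0,\dots,C_h$ be flip classes on $\ell$ with pairwise disjoint $D(C_j)$. If $\prod\theta_{C_j}$ has a twisted term $\bn$, then some $C_j$ contains a twisted array.
\end{lemma}

\begin{proof}
Let $p,q$ be marked central sites, each a corner of the other, with common neighbors $v,v'$. We first claim that in any flip class, $n_p=n_q=-1$ implies $n_v=n_{v'}=1$. If both entries are $0$, the flip at $p$ gives $n_q=-2$. If $n_v=1$ and $n_{v'}=0$, we can flip at $p$ and $q$ alternately forever. The entry at the other corner of $p$ next to $v$ then grows without bound. This proves the claim.

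Let $\bn$ be a term of $\prod u^{\bn^j}$ with $\bn^j\in C_j$. If $n_p=-1$, then $n^j_p=-1$ for the unique $j=j(p)$ with $p\in D(C_j)$, and the other factors vanish at $p$. Moreover, no square $u_v^2$ is expanded using $u_p$. The flip of $\bn$ at $p$ arises by flipping $\bn^{j(p)}$, as both flips are multiplication by $\varphi$ in the proof of Lemma \ref{lem:polar}. So we can follow flips in the factors, and $\bn$ generates a flip class.

Suppose that $n_p=n_q=-1$ for a pair as above. Both terms of $u_v^2$ are then forbidden, so exactly one factor has entry $1$ at $v$. Call it the owner of $v$. If $j(p)=j(q)$, this factor owns $v$ and $v'$ by the claim. Otherwise $j(p)$ and $j(q)$ own one each. Indeed, if $j(p)$ owned neither, its flip at $p$ would make its entry at $q$ negative.

Now let $v$ be an inner edge, with neighbors $N,S,E,W$ and owner $j$ in the array of \ref{F}. Suppose, say, that $j(E)\ne j$. Then $j(N)=j(S)=j$, and $j$ does not own the other edges which $E$ shares with $N$ and $S$. Flipping $\bn^j$ at $N$ and then at $S$ changes its entry at $E$ from $0$ to $-1$, a contradiction. So $j(\cdot)$ takes a single value $j$ on the marked vertices and faces.

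Flips at marked faces therefore change only $\bn^j$. The arrays of \ref{F} show that the other factors vanish at all marked sites. Hence $\bn^j$ agrees with $\bn$ there.
\end{proof}

\begin{lemma}\label{lem:no lift}
If $\widetilde C$ is a flip class on $\ell_\epsilon$, the specialization of $\theta_{\widetilde C}$ has no twisted term.
\end{lemma}

\begin{proof}
Suppose that a twisted $\bn$ arises from $Y^\bk$ in \eqref{eq:Y}. Then $\bk$ is $-1$ on marked faces, and squares at marked edges are expanded using the vertex variables. Let $\bm\in\widetilde C$ be the term of $Y^\bk$ in which every $u_v^*$ is expanded using the vertex variables. Then $\bm$ is $-1$ on marked faces, is congruent to $\bn$ modulo $2$ on edges, and satisfies \eqref{eq:vertex}. Let $Q\subset\widetilde C$ be the cube generated from $\bm$ by moves at marked faces. Equation \eqref{eq:vertex} holds throughout $Q$.

Let $v$ be an inner edge. By symmetry, we write $N,S$ for its vertices and $E,W$ for its faces. By \ref{F}, some $\bm'\in Q$ is odd on all edges at $N$ and $S$. A move at such an edge with entry $-1$ must raise the adjacent marked face, so it lowers the adjacent vertices. Making all these moves around $N$ leaves the entry $1-\frac12\sum|m'_{v'}|$ at $N$, the sum being over the four edges $v'$ at $N$. So each $m'_{v'}$ is $\pm1$, and the resulting entry is $-1$. The same holds for $S$.

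We claim that the moves of $\bm'$ at $E$ and $W$ both take the entry at $v$ to $0$. Otherwise $m'_v=1$, and the move at $E$, say, raises it. This move lowers the other edges $v_1,v_2$ which $E$ shares with $N$ and $S$, so their entries are $1$. Make the edge moves just described around $N$ and $S$. None is at a neighbor of $E$. We reach an array that is $-1$ at $E,N,S$, with the move at $E$ unchanged.

Consider the cube generated at $E,N,S$. In it, none of $v,v_1,v_2$ can have entry $-1$, since either flip there would create an entry $-2$. The move at $E$ lowers $v_1$, so the move at $N$ must raise $v_1$, and hence lowers $v$. Likewise the move at $S$ lowers $v$. Together they give the entry $-1$ at $v$. This contradiction proves the claim.

For a member of $Q$ and a marked face $P$, put $\eta_P=1$ if the move at $P$ raises its northern neighbor, and $\eta_P=-1$ otherwise. For an inner edge $v$ between faces $P,P'$, the sign $\eta_P\eta_{P'}(-1)^{m_v}$ is constant on $Q$. By the claim it is $-1$. Multiply over the twelve edges between consecutive faces of the ring $\max(|i|,|j|)=3$. We find that an even number of these edges are odd. But in $\bn$, all except $(0,3)$ are odd.
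\end{proof}

\subsection{Proof of Theorem \ref{thm:isolated}}
By Lemma \ref{lem:exist}, we can choose a flip class $C$ on $\ell$ that contains a twisted array, with $\deg\theta_C$ as small as possible. In each series there are supercuspidal representations $\sigma$ whose reducibility point with $\rho$ is arbitrarily large \cite[Theorem 1.5.1]{Moe11}. When it is large enough, \ref{R3} shows that $(C,\sigma)$ is admissible. So $\pi=\pi(C,\sigma)$ is unitary. It is not of good parity.

Suppose that $\pi_k\to\pi$ with $\pi_k\ne\pi$, and pass to a subsequence as in \ref{U4}. For large $k$ the good part of $\pi_k$ is $\sigma$. Thus $\pi_k=\tau_k\rtimes\pi(C^k,\sigma)$ with $\tau_k$ unitary. By \cite{Tad86}, $\tau_k$ is a product of twists $u_\rho(a,b)\abs^z$ with $|\operatorname{Re}z|<\frac12$, and along a subsequence these tend to variables $u_p$ on $\ell$. By Lemma \ref{lem:cube}, $C^k$ is a product of classes on $\ell$ and on lines $\ell_\epsilon$ with $\epsilon\to0$. Degrees and supports are bounded, so we may assume that only the $\epsilon$ vary. The limit of the characters is then
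\[
\theta_{C_0}\,g_1\cdots g_h\rtimes\sigma,
\]
where each $g_j$ is a specialization of positive degree. Here $h\ge1$, since otherwise the sequence would be constant. Hence $\deg\theta_{C_0}<\deg\theta_C$.

The constituents of the limit are unitary, so it is thin. Thus, for a central site $p$, the least exponents of $u_p$ in the factors add up to at least $-1$. Remove from each factor its least power of $u_p$ if that power is positive, and redistribute these powers among the $g_j$. In this way we make the sets $D(C_0),D(g_1),\dots,D(g_h)$ disjoint without raising $\deg\theta_{C_0}$. Each $g_j$ remains a sum of specializations of flip classes. It is effective and thin, so it is also a sum of flip classes on $\ell$.

The limit contains $\pi$, so it has a twisted term. By Lemma \ref{lem:inherit}, so does $\theta_{C_0}$ or some $g_j$. The first contradicts the choice of $C$, and the second contradicts Lemma \ref{lem:no lift}. Therefore $\pi$ is isolated.

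A representation of Arthur type that is not of good parity is unitarily induced from a proper Levi subgroup, by a theorem of M{\oe}glin (see \cite[\S2.2]{HJLLZ25}). Such a representation is not isolated. Hence $\pi$ is not of Arthur type. \qed

\end{document}
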